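# Beyond Melnikov's approximation dominance. Fast quasi periodic forcing of order one.

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We obtain an asymptotic formula for the separatrix splitting of a pendulum coupled to any number of fast rotators, including couplings for which Melnikov's formula fails. Each relevant Melnikov coefficient is multiplied by an explicit sum over trees, which is shown to be positive. The formula gives the splitting vector and all eigenvalues of the splitting matrix, for almost every rotation vector and all sufficiently large forcing rapidities. In the isochronous case the coupling can be any positive number. For the golden mean the correction is a single entire function.*

## §0. Introduction.

Consider a pendulum interacting with $n\ge2$ fast rotators:
$$\mathcal H=\omega\cdot A+\frac{A\cdot A}{2J}+\frac{I^2}2+(\cos\varphi-1)\,\big(1+\mu f(\alpha)\big),\qquad \omega=\eta^{-1/2}\omega_0 .\tag{0.1}$$
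Here $(I,\varphi)\in\mathbb R\times\mathbb T$ and $(A,\alpha)\in\mathbb R^n\times\mathbb T^n$ are conjugate variables, $\eta\to0$, and $1\le J\le\infty$. The case $J=\infty$ is called *isochronous*. We write $|\nu|=\sum_j|\nu_j|$ and $f=\sum_{\nu\ne0}f_\nu e^{i\nu\cdot\alpha}$. For some $C_0,\kappa>0$ and all $\nu\neq0$ we assume
$$|\omega_0\cdot\nu|\ge C_0^{-1}|\nu|^{-(n-1+a)},\tag{0.2}$$
$$0\le f_\nu=f_{-\nu}\le C_0e^{-\kappa|\nu|},\qquad f_\nu\ge C_0^{-1}e^{-\kappa|\nu|}\ \text{ if }|\nu|\le\eta^{-1}.\tag{0.3}$$
The constant $a>0$ will depend only on $n$. For every $a>0$, (0.2) holds for almost all $\omega_0$, and for all algebraic $\omega_0$ with rationally independent components, [Sc].

The torus $\varphi=I=0$, $A=0$ is invariant. Its whiskers meet the section $\varphi=\pi$ in two graphs $A^u(\alpha)$, $A^s(\alpha)$, constructed in §2. We study:

- the splitting vector $\Delta=A^u-A^s$;
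- the corresponding difference $\Delta h_0$ of the pendulum energy $h_0=\frac12I^2+\cos\varphi-1$;
- the splitting matrix $D=\partial_\alpha\Delta(0)$ at the homoclinic point $\alpha=0$.

Melnikov's approximation of $\Delta$ is the gradient of $\sum_\nu M_\nu e^{i\nu\cdot\alpha}$, where
$$M_\nu=\mu f_\nu\,\frac{2\pi\,\omega\cdot\nu}{\sinh(\frac\pi2\omega\cdot\nu)} .\tag{0.4}$$

For $n=2$, golden mean $\omega_0$, and $\mu$ smaller than a power of $\eta$, the dominance of (0.4) in $\Delta h_0$ was proved in [DGJS] for $J=\infty$. Gallavotti, Gentile and Mastropietro, [GGM], obtained it for finite $J$ as well, and left the determinant of $D$ open except along special sequences of $\eta$. Their perturbation is $\mu f(\alpha)\cos\varphi$, which is equivalent to (0.1) when $J=\infty$; see §7.

Transversality was later obtained in [Sa], [LMS], and for all small $\eta$ in [DG]. Quadratic frequencies are treated in [DGG1], [DGG2], and the maximal splitting for cubic frequencies in [DGG1], [DGG3]. These works prove that first order dominates. For instance [DGG1] requires $\mu=\eta^p$ with $p>3$, or $p>2$ for the coupling (0.1).

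With *one* fast frequency, forcing of order one is understood: a Stokes constant replaces the Melnikov coefficient, [Ge], [Tr], [BFGS]. A slow frequency has recently been added in [Gu]. With several fast frequencies, forcing of order one was studied numerically and by averaging in [Si], but we know of no proof of an asymptotic formula. We give one here.

Set
$$Q=\eta^{-1/(2n)},\qquad \bar\mu=|\mu|(1+Q^2/J),\qquad E(\nu)=\kappa|\nu|+\tfrac\pi2|\omega\cdot\nu| .$$
Let $E_1\le\dots\le E_n$ be the successive minima of the norm $E$ on $\mathbb Z^n$. A vector $\nu\ne0$ is *relevant*, written $\nu\in\mathcal R$, if
$$E(\nu)\le2E_n,\qquad E(\nu')+E(\nu-\nu')\ge E(\nu)+\tfrac12E_1\quad\text{for all }\nu'\in\mathbb Z^n\setminus\{0,\nu\} .\tag{0.5}$$

Let $\vartheta$ be a tree on the nodes $1,\dots,h$, with labels $\nu_v\in\mathbb Z^n$ (zero allowed) adding up to $\nu$. For each line $\ell$ choose one of its two sides. A subscript $\ell$ denotes the sum over the nodes on that side, as in $\nu_\ell$ or $y_\ell$. The line is *null* if $\nu_\ell\in\{0,\nu\}$. The labels are *admissible* if no line is null and $\sum_v|\nu_v|\le|\nu|+|\nu|^{1/2}$.

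Put $c_0=1$, $c_\nu=\mu f_\nu$ for $\nu\neq 0$, and $x_\ell=\omega_0\cdot\nu_\ell/\omega_0\cdot\nu$. For $\nu\in\mathcal R$ define
$$\Theta_\nu=\frac1{c_\nu}\sum_{h\ge1}\frac{2^{h-1}}{h!}\sum_{\vartheta}\ \sum_{\rm admissible}\ \int_{y_v\ge0}dy\;\delta\Big(1-\sum_v y_v\Big)\prod_v c_{\nu_v}y_v\prod_{\ell=vv'}\frac{1+\nu_v\cdot\nu_{v'}/J}{(x_\ell-y_\ell)^2}.\tag{0.6}$$
The series converges (§1), and $\eta$ does not appear in it. Its term $h=1$ equals $1$ and corresponds to Melnikov's approximation.

**Theorem 1.** *For each $n\ge2$ there is $a>0$ with the following property. Assume (0.2), (0.3), and set $\varepsilon=Q^{-1/5}$. For all sufficiently small $\eta$, uniformly in $J\in[1,\infty]$ and in $\mu>0$ with $\bar\mu\le Q^a$:*

*(i) $\Theta_\nu\ge1-\varepsilon$ for all $\nu\in\mathcal R$.*

*(ii) For all $\alpha\in\mathbb T^n$,*
$$\begin{aligned}\Delta(\alpha)&=-\sum_{\nu\in\mathcal R}M_\nu\Theta_\nu\,\big[\nu\sin\nu\cdot\alpha+O(\varepsilon|\nu|)\big],\\ \Delta h_0(\alpha)&=\sum_{\nu\in\mathcal R}M_\nu\Theta_\nu\;\omega\cdot\nu\,\big[\sin\nu\cdot\alpha+O(\varepsilon)\big].\end{aligned}$$

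*(iii) The matrix $-D$ is positive definite, so the homoclinic intersection is transversal. Its ordered eigenvalues are those of $\sum_{\mathcal R}M_\nu\Theta_\nu\,\nu\otimes\nu$, up to factors $1+O(\varepsilon)$. In particular*
$$\det(-D)=\frac{1+O(\varepsilon)}{n!}\sum_{\nu^1,\dots,\nu^n\in\mathcal R}\det(\nu^1,\dots,\nu^n)^2\prod_{j=1}^nM_{\nu^j}\Theta_{\nu^j}.$$

For $J=\infty$ this covers every fixed $\mu>0$, and $\mu$ may even grow as a small power of $\eta^{-1}$. For fixed $J<\infty$ it covers $\mu=O(\eta^{p})$ with some $p<1/n$. No small value of $\eta$ is excluded.

**Theorem 2.** *Let $n=2$, $\omega_0=(1,\gamma)$ with $\gamma=\frac12(\sqrt5-1)$, and $f_\nu=e^{-\kappa|\nu|}$ for $0<|\nu|\le\eta^{-1}$. Then $\mathcal R$ consists of Fibonacci vectors. There is an entire function $\Theta(\mu,\zeta)$, independent of $\kappa$, such that*
$$\Theta_\nu=\Theta(\mu,\ \mu\,\nu\cdot\nu/J)+o(1)\qquad(\eta\to0),$$
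*uniformly for $\nu\in\mathcal R$ and bounded $\bar\mu$. The Taylor coefficients of $\Theta$ are nonnegative, $\Theta(0,0)=1$, and both first order coefficients are positive.*

*For $J=\infty$ and any fixed $\mu>0$, the eigenvalues of $D$ are therefore asymptotic to Melnikov's multiplied by $\Theta(\mu,0)>1$. The same asymptotics holds for $\mu<0$ outside the discrete set of zeros of $\Theta(\cdot,0)$.*

The proof uses a reduced action as in Berti and Bolle, [BB], and a tree expansion in the spirit of Gallavotti, [Ga]. The main observation is that a tree contributing appreciably to a relevant harmonic has no resonant line. All its denominators are then squares of real numbers that stay away from zero.

## §1. Relevant harmonics.

In exponents of $Q$, the letter $C$ denotes constants depending only on $n$. Elsewhere it may also depend on $a,\omega_0,\kappa,C_0$. We first take $a$ small and then $Q$ large. Note that $\eta^{1/2}\le Q^{-2}$. We use the scales
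$$\Lambda=Q^{1+a},\quad \delta=Q^{-6a},\quad P=\delta\Lambda=Q^{1-5a},\quad P'=Q^{1+3a},\quad \sigma=Q^{-1+6a},\quad H=Q^{8a}.$$

By (0.2), $E_1\ge C^{-1}Q^{n/(n+a)}$. The unit ball of $E$ has volume of order $Q^{-n}$, so Minkowski's second theorem gives $E_1\cdots E_n\le CQ^n$. Hence
$$Q^{1-a}\le E_1\le 2E_n\le\Lambda .\tag{1.1}$$
Using (0.2) again, for $\nu\in\mathcal R$ we get
$$Q^{1-Ca}\le|\nu|,\,|\omega\cdot\nu|\le C\Lambda,\qquad |M_\nu|\ge|\mu|e^{-E(\nu)} .\tag{1.2}$$

Fix $\nu\in\mathcal R$. By symmetry we may suppose $\lambda=\omega\cdot\nu>0$. Give the nodes of a tree, besides the $\nu_v$, real labels $k_v$ with $\sum k_v=\lambda$. Define the *momentum* of a line and the *excess* of the tree by
$$p_\ell=\omega\cdot\nu_\ell-k_\ell,\qquad X=\sum_v\big(\kappa|\nu_v|+\tfrac\pi2|k_v|\big)-E(\nu)\ge0 .$$
The two sides of a line have opposite momenta. Therefore $E(\nu_\ell)+E(\nu-\nu_\ell)\le E(\nu)+X+\pi|p_\ell|$, and (0.5) gives
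$$|p_\ell|\ge E_1/8\gg P\qquad\text{if $\ell$ is not null and }X\le Q^{2/3}.\tag{1.3}$$

Taking $k_v=\lambda y_v$, we find that in (0.6)
$$|x_\ell-y_\ell|\ge\varsigma:=E_1/(8\lambda)\ge Q^{-Ca}.\tag{1.4}$$
There are $h^{h-2}$ trees, each $\nu_\ell$ ranges over a fixed finite set, and $\prod y_v$ has integral $1/(2h-1)!$. So (0.6) converges absolutely.

The constructions below are holomorphic in $\mu$ on the complex disc $\bar\mu\le Q^a$, whose radius exceeds $Q^{-2}$. By Schwarz's lemma, a uniform bound for a quantity vanishing at $\mu=0$ can therefore be multiplied by $Q^2|\mu|$.

## §2. The splitting potential.

Let $\beta=J^{-1/2}$ and $\varphi_0(t)=4\arctan e^t$. Write
$$\varphi=\varphi_0+u^0,\qquad \alpha=\psi+\omega t+\beta u^1,\qquad u=(u^0,u^1).$$
The action is
$$\mathcal A(u,\psi)=\int\big(\tfrac12\dot\varphi^2+\tfrac12\dot u^1\cdot\dot u^1+U\big)\,dt,\qquad U=(1-\cos\varphi)(1+\mu f(\alpha)).$$
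Its variational derivative is $\mathcal A'(u)=-\ddot u-F(u)=\mathcal Lu-N(u)$, where
$$F=(\sin\varphi_0,0)-\partial_uU,\qquad \mathcal Lu=-\ddot u+(u^0\cos\varphi_0,0),$$
$$N=(N_0,0)-\mu\big(f(\alpha)\sin\varphi,\ \beta(1-\cos\varphi)\nabla f(\alpha)\big),\qquad N_0=\sin\varphi_0+u^0\cos\varphi_0-\sin\varphi .$$

Define
$$\Omega(\rho,\kappa')=\{(t,\psi):\ |{\rm Im}\,t|<\rho,\ |{\rm Im}(\psi+\omega t)|_\infty<\kappa'\},$$
and let $\Omega=\Omega((1-\delta)\frac\pi2,(1-\delta)\kappa)$. Functions on these domains are holomorphic and periodic in $\psi$. A subscript $\nu$ denotes a Fourier coefficient in $\psi$. Time integrals run along horizontal lines. With $\tau=1+|{\rm Re}\,t|$, put
$$\|g\|_0=\sup\tau^3|g|,\qquad \|u\|=\|u^0\|_0+\|\dot u^0\|_0+\sup\big(|u^1|+\tau^2|\dot u^1|\big).$$
Shifting the contours in $\psi$ and $t$ gives, for $g$ defined on $\Omega$,
$$\Big|\int g_\nu\,dt\Big|\le C\|g\|_0\,e^{-(1-\delta)E(\nu)}.\tag{2.1}$$

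Fix an even function $\chi\ge0$ with integral $1$, whose Fourier transform is smooth and supported in $[-1,1]$. Let $u=Gg$ be the solution of
$$\mathcal Lu=g+\chi\,m(\psi),\qquad\int\chi u\,dt=0 .$$
It is given, component by component, by
$$m=-\frac{\int\xi_1g}{\int\xi_1\chi},\qquad u=-\xi_2\int_{-\infty}^t\xi_1(g+\chi m)+\xi_1\int^t\xi_2(g+\chi m).$$
The constraint fixes the constant in the last primitive. For $u^0$ we take $\xi_1=1/\cosh t$ and $\xi_2=\frac12(\sinh t+t/\cosh t)$. For $u^1$ we take $\xi_1=1$ and $\xi_2=t$. On $\Omega$,
$$\|Gg\|+\|G\dot g\|+\sup|G\ddot g|\le Q^{Ca}\|g\|_0 .\tag{2.2}$$
The first bound follows from the formula, using $\int_{-\infty}^t=-\int_t^{\infty}$ when ${\rm Re}\,t>0$. The second follows after one integration by parts. For the third, use $G\mathcal Lg=g-\xi_1\int\chi g/\int\chi\xi_1$.

**Lemma 1.** *The problem $\mathcal A'(u)=\chi m(\psi)$, $\int\chi u=0$ has a unique solution on $\Omega$ with $\|u\|\le Q^{-1/2}$. Its action $L(\psi)$ is even, and*
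$$\sup|u|\le Q^{Ca}\eta,\qquad |L_\nu|\le|\mu|Q^Ce^{-(1-\delta)E(\nu)}\quad(\nu\neq0).\tag{2.3}$$
*Suppose that $\|u^*\|\le Q^{-1/2}$, $\int\chi u^*=0$ and $\mathcal A'(u^*)=\chi m^*+r$. Then*
$$\mathcal A(u^*)-L=\int\mathcal B(r,r)\,dt,\qquad \|\mathcal B(g,g')\|_0\le Q^C\|g\|_0\|g'\|_0,\tag{2.4}$$
*where $\mathcal B$ is bilinear, depends on $u^*$, and acts at fixed $\psi$.*

*Proof.* We must solve $u=GN(u)$. Let $f_1=(\omega\cdot\nabla)^{-1}f$. By (0.2), $f_1$ and its first two derivatives are $O(Q^{Ca}\eta^{1/2})$ for $|{\rm Im}\,\alpha|_\infty<(1-\frac\delta2)\kappa$. For any $g(t)$,
$$f(\alpha)\,g=\frac d{dt}\big(f_1(\alpha)g\big)-f_1(\alpha)\,\dot g-\beta\,\dot u^1\cdot\nabla f_1(\alpha)\,g,\tag{2.5}$$
and likewise for $\nabla f$. So, on the ball $\|u\|\le\delta^2$, the part of $GN$ containing $\mu$ has norm at most $Q^{Ca}\eta^{1/2}$. The other part has norm at most $Q^{Ca}\|u\|^2$.

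By Cauchy's estimate, $GN$ has Lipschitz constant $Q^{Ca}(\eta^{1/2}+R)$ on the ball of radius $R\le Q^{-1/2}$. It is thus a contraction, and its fixed point satisfies $\|u\|\le Q^{Ca}\eta^{1/2}$ and $\|u-GN(0)\|\le Q^{Ca}\eta$. Applying (2.5) twice to $N(0)$, and then (2.2), gives $\sup|GN(0)|\le Q^{Ca}\eta$.

Uniqueness implies $u(-t,-\psi)=-u(t,\psi)$, so $L$ is even. The bound on $L_\nu$ is (2.1) combined with Schwarz's lemma.

Finally let $d=u^*-u$ and $N'=\int_0^1 \partial_uN(u+sd)\,ds$. Then $d=(1-GN')^{-1}Gr$, with $\|GN'\|\le\frac12$. The first variation of $\mathcal A$ at $u$ vanishes on $d$, so the difference of the actions is $\int_0^1(1-s)\mathcal A''(u+sd)[d,d]\,ds$. This has the form (2.4). ∎

All these estimates hold separately on each horizontal line. For real $t$ and fixed $\psi$ with $|{\rm Im}\,\psi|_\infty<\kappa/2$, the existence proof and (2.4) also work with $\chi$ replaced by the Dirac mass at $0$.

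That solution has $\varphi(0)=\pi$ and $\alpha(0)=\psi$. On each half line it is a true motion tending to the torus, with $A(t)=\int_{\mp\infty}^t\partial_\alpha U$. This constructs the graphs $A^u,A^s$. If $S(\psi)$ is its action, then $\nabla S=\int\partial_\psi U\,dt=\Delta$.

**Lemma 2.** *For $|{\rm Im}\,\psi|_\infty<\delta$, the motion of Lemma 1 crosses $\varphi=\pi$ at a time $t_0(\psi)=O(Q^{Ca}\eta)$. With $\alpha(\psi)=\psi+\omega t_0+\beta u^1(t_0,\psi)$,*
$$S(\alpha(\psi))=L(\psi)+O\big(Q^C|\nabla L(\psi)|^2\big).\tag{2.6}$$

*Proof.* The holomorphic function $t_0$ exists by (2.3) and Rouché's theorem. The constraint gives $\nabla L=\int\partial_\psi U\,dt$. Integrating the equation for $u^1$ yields $m^1=\beta\nabla L$. Multiplying the full equation by $(\dot\varphi,\dot u^1)$ and integrating yields
$$m^0\int\chi\dot\varphi+m^1\cdot\int\chi\dot u^1=-\omega\cdot\nabla L .$$
Hence $|m|\le Q^C|\nabla L|$.

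Translate the motion in time by $t_0$. This does not change its action. The translated motion satisfies the Dirac constraint at $\alpha(\psi)$, with residual $r=m\,\chi(\cdot+t_0)$. Now apply (2.4) to the Dirac problem. ∎

## §3. Elimination of the resonances.

Let $\langle\cdot\rangle$ be the average over $\psi$, and let $\tilde F=F-\langle F\rangle$. Fix a smooth even function $\phi$ with values in $[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Let $K_P$ be the convolution in time with symbol $K_P(p)=\phi(p/P)/p^2$. Its kernel is $P^{-1}K(Pt)$, where $K$ and $\dot K$ are bounded and rapidly decreasing. Thus
$$P^2\|K_Pg\|_0+P\|\partial_tK_Pg\|_0\le C\|g\|_0 .\tag{3.1}$$

We first construct an averaged correction $b(t)$ of the separatrix, which must be controlled close to $t=\pm i\pi/2$. On $\Omega'=\Omega(\frac\pi2-\frac1\Lambda,\frac\kappa2)$ let $\varrho=\min(1,|t-i\frac\pi2|,|t+i\frac\pi2|)$, and put
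$$\|g\|_j=\|\varrho^jg\|_0,\qquad \|b\|_*=\|b^0\|_2+\sup\big(\varrho^2|b^1|+\varrho^3\tau^2|\dot b^1|\big).$$

**Lemma 3.** *On $\Omega'$ the system*
$$b=G\langle N(b+z')\rangle,\qquad z'=K_{P'}\tilde F(b+z')\tag{3.2}$$
*has a solution with $\|b\|_*+\|z'\|_2\le CQ^{-3}$ and $\beta\|(0,b^1)\|_*\le CQ^{-5+a}$.*

*Proof.* If $g$ depends only on $t$, then $\|Gg\|_*\le C\|g\|_4$. Where $\varrho\ge\frac12$, this follows by computing $G$ along the real axis and vertical segments. Near a singularity, the homogeneous equation for $u^0$ has solutions $O(\varrho^{-1})$ and $O(\varrho^2)$ with Wronskian $1$. Variation of constants along radii then gives $u^0=O(\varrho^{-2})\|g\|_4$. For $u^1$ one simply integrates twice.

For real $s$ we have $\varrho(t)\le(1+\Lambda|s|)\varrho(t-s)$. Since $P'\ge\Lambda$, (3.1) holds for $K_{P'}$ in the norm $\|\cdot\|_2$. In particular $\|K_{P'}g\|_2\le CQ^{-4a}\|g\|_4$.

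Use the norm $\max(\|b\|_*,Q^{2a}\|z'\|_2)$ and the ball of radius $Q^{-5/2}$, on which $|b+z'|\le Q^{-1/3}$. There $F$ and $N$ take values in the space $\|\cdot\|_4$, with Lipschitz constant $CQ^a$ with respect to $\|b\|_*+\|z'\|_2$. Since $f$ has zero mean, $\langle N(b)\rangle=(N_0(b),0)$.

It follows that the Lipschitz constant of $\langle N(b+z')\rangle$ with respect to $b$ is only $CQ^{a-1/3}$. So the right sides of (3.2) define a map with Lipschitz constant $CQ^{-a}$ in the chosen norm.

At the origin the first component of this map vanishes. By (2.5), the second satisfies $\|K_{P'}F(0)\|_2\le C|\mu|\eta^{1/2}/P'\le CQ^{-3-2a}$. This proves the first bound.

The $u^1$ component of $\langle N(b+z')\rangle$ vanishes at $z'=0$ and contains the factor $\beta\mu$. Since $\beta^2|\mu|\le Q^{a-2}$, the second bound follows. ∎

The function $b^1$ need not decay at infinity. To be able to take Fourier transforms we set
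$$T=e^{2\Lambda},\qquad b_T=(b^0,\ e^{-t^2/T^2}b^1).$$
On $\Omega$ define $z$ and $z_T$ by
$$z=K_P\tilde F(b+z),\qquad z_T=K_P\tilde F(b_T+z_T).\tag{3.3}$$
By (3.1), both maps are contractions of the ball $\|z\|_0\le Q^{-1}$, with constant $Q^{-2+Ca}$. Moreover $\|\dot z\|_0\le Q^{-1+Ca}$. Let $\Phi(\psi)=\int\partial_\psi U\,dt$, with the partial derivative evaluated at $u=b_T+z_T$.

**Lemma 4.** *For $\nu\in\mathcal R$ we have $|i\nu L_\nu-\Phi_\nu|\le|\mu|\,e^{-E(\nu)-P}$.*

*Proof.* The function $u^*=b+z$ lies in the ball of Lemma 1. It satisfies the constraint because $K_P\chi=0$. Let $\Pi$ be the convolution with symbol $1-\phi(p/P)$. By (3.2) and (3.3), the residual of $u^*$ is
$$r=\langle F(b+z')-F(b+z)\rangle-\Pi\tilde F(u^*).$$

Consider a symbol supported in $|p|\le p_0\le Q^2$ and bounded together with five derivatives. Its kernel is entire and is $O(p_0\tau^{-5}e^{p_0|{\rm Im}\,t|})$. Apply it to a function $g$ on $\Omega(\rho,\kappa')$, and shift the convolution to the line of height $y$, with $|y|\le\rho$. The $\nu'$-th coefficient of the result is bounded by
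$$Q^C\|g\|_0\,\tau^{-3}\exp\big(-\kappa'|\nu'|-y\,\omega\cdot\nu'+p_0|y-{\rm Im}\,t|\big).\tag{3.4}$$
For $\Pi$ on $\Omega$, the choice $y=\pm\rho$ gives
$$\|r_{\nu'}\|_0\le e^{-(1-\delta)E(\nu')+CP}\qquad(\nu'\ne0).\tag{3.5}$$

Next apply (3.4) to $(K_{P'}-K_P)\tilde F(b+z')$, which is defined on $\Omega'$, with $p_0=2P'$. We estimate it on the smaller domain $\Omega''=\Omega((1-\delta)\frac\pi2,\frac\kappa4)$.

- If $|\omega\cdot\nu'|\ge4P'$, take $y={\rm Im}\,t\pm\delta$. The harmonic $\nu'$ then carries a factor $e^{-\kappa|\nu'|/4-2\delta P'}$.
- Otherwise take $y={\rm Im}\,t$. The factor is $e^{-\kappa|\nu'|/4}$, and (0.2) forces $|\nu'|\ge C^{-1}Q^{1-4a}$.

So on $\Omega''$ the function $z'$ solves the first equation (3.3) up to $\exp(-C^{-1}Q^{1-4a})$. That equation is a contraction on $\Omega''$ too, so $z-z'$ is equally small. Hence
$$\|r_0\|_0\le e^{-\Gamma},\qquad \Gamma=C^{-1}Q^{1-4a},\qquad P\ll\Gamma\ll E_1 .\tag{3.6}$$

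By (2.4),
$$\nabla L=\int\partial_\psi U\big|_{u^*}\,dt+\int r\cdot\partial_\psi z\,dt-\nabla\int\mathcal B(r,r)\,dt .$$
Expand $r$ and $z$ in harmonics, noting that $\langle z\rangle=0$, and use (2.1), (3.5), (3.6). The $\nu$-th coefficient of the last two terms is bounded by a sum, over $\nu'+\nu''+\nu'''=\nu$, of
$$e^{CP}e^{-(1-\delta)(E(\nu')+E(\nu'')+E(\nu'''))},$$
with an extra factor $e^{-\Gamma}$ if $\nu'=0$ or $\nu''=0$. If neither vanishes, the three norms add up to at least $E(\nu)+\frac12E_1$. This is (0.5) when $\nu'\ne\nu$, and it is obvious when $\nu'=\nu$. The sum is therefore at most
$$e^{CP}e^{-(1-2\delta)(E(\nu)+\Gamma)}\sum_{\nu',\nu''}e^{-\delta E(\nu')-\delta E(\nu'')}\le e^{-E(\nu)-3P}.$$

Finally, $|b_T-b|\le C\tau/T$, and every term of $F$ or $\partial_\psi U$ depending on $u^1$ is $O(Q^C\tau^{-3})$. The contraction estimate for (3.3), with weight $\tau^2$, gives $\sup\tau^2|z_T-z|\le Q^C/T$. So replacing $u^*$ by $b_T+z_T$ changes the first integral by $O(Q^C/T)$, which is negligible. Schwarz's lemma supplies the factor $|\mu|$. ∎

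## §4. The tree expansion.

Write $g(t)=\int e^{-ikt}\hat g(dk)$, and define
$$[g]_\rho=\int e^{\rho|k|}|\hat g|(dk)+\sup_k e^{\rho|k|}|k\hat g(k)| .$$
An atom of $\hat g$ at $k=0$ is allowed. This is a Banach algebra norm.

By Lemma 3, on the lines ${\rm Im}\,t=\pm(\frac\pi2-\frac1\Lambda)$ we have $\int|b^0|\le CQ^{-3}\Lambda$ and $\beta\int|\dot b_T^1|\le CQ^{-5+a}\Lambda^2$. On the real line $\beta\int|b^1_T|\le CQ^{-5+a}T$, which we use for $|k|\le1/T$. The range $|k|\ge1/T$ then costs a factor $C\log T$ in the norm of $b_T^1$. Hence
$$[b^0]_\rho+Q\beta[b^1_T]_\rho\le Q^{-1+Ca}\qquad\text{for }0\le\rho\le\tfrac\pi2-\tfrac2\Lambda .\tag{4.1}$$

For $s\in\{0,\pm1\}$ and $\nu'\in\mathbb Z^n$ let $q=(s,\beta\nu')$. Then
$$U(b_T+z)=\sum_{\nu',s}c_{\nu'}\,e^{i\nu'\cdot(\psi+\omega t)}\,V_{\nu',s}(t)\,e^{iq\cdot z},\qquad V_{\nu',s}=V_s\,e^{iq\cdot b_T},$$
where $V_0=1$ and $V_{\pm1}=-\frac12e^{\pm i\varphi_0}$. Since $e^{-i\varphi_0}=\coth^2\frac12(t-i\frac\pi2)$, a residue computation gives
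$$\hat V_{-1}(k)=\hat V_{1}(-k)=-\tfrac12\delta(k)+\frac{2k\,e^{-\pi k/2}}{1-e^{-2\pi k}},\qquad [V_s]_\rho\le C(\tfrac\pi2-\rho)^{-2}.\tag{4.2}$$

Multiply the right side of (3.3) by a complex parameter. It remains a contraction for parameters of modulus at most $2$, so the Taylor series in the parameter converges at $1$. This series expresses $\Phi_\nu$ as a sum over trees on $1,\dots,h$, a root $v_0$, and labels $(\nu_v,s_v)$ with $\sum\nu_v=\nu$, of the values
$$\frac{2\pi\, i\nu_{v_0}}{h!}\int\delta\Big(\lambda-\sum_v k_v\Big)\prod_vc_{\nu_v}\hat V_{\nu_v,s_v}(dk_v)\prod_{\ell=vv'}q_v\cdot q_{v'}\,K_P(p_\ell).\tag{4.3}$$
The subtraction of $\langle F\rangle$ imposes one restriction: for each line, the side away from the root must have nonzero total harmonic.

Let $\bar\Theta_\nu\ge1$ be (0.6) with $|\mu|$ and $|\nu_v\cdot\nu_{v'}|$ in place of $\mu$ and $\nu_v\cdot\nu_{v'}$.

**Lemma 5.** *The contributions to (4.3) with $h$ nodes and excess at least $X$ have total absolute value at most*
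$$|\mu|Q^C(CQ^{-a})^h\,e^{-(1-\sigma)(E(\nu)+X)} .$$
*The same holds for the terms of $M_\nu\bar\Theta_\nu$.*

*Proof.* Insert at each node the weight $e^{(1-\sigma)(\kappa|\nu_v|+\frac\pi2|k_v|)}$. It suffices to bound the weighted sum by $|\mu|Q^C(CQ^{-a})^h$.

Expand $e^{iq\cdot b_T}$, and use (4.1) and $|\nu'|^j/j!\le Q^je^{|\nu'|/Q}$. This gives $|\hat V_{\nu',s}|\le e^{|\nu'|/Q}\hat V$ for a single positive measure $\hat V$ with $[V]_{(1-\sigma)\pi/2}\le C\sigma^{-2}$.

Suppose that $j$ nodes have $\nu_v\ne0$. At most $j-1$ lines join two such nodes. On these lines
$$|q_v\cdot q_{v'}|\le(1+\beta^2Q^2)(1+|\nu_v|/Q)(1+|\nu_{v'}|/Q),$$
and on the others $|q_v\cdot q_{v'}|\le1$. We have $|\mu|^j(1+\beta^2Q^2)^{j-1}\le|\mu|Q^{ah}$ and $(1+|\nu_v|/Q)^{\deg v}\le(\deg v)!\,e^{1+|\nu_v|/Q}$. Cayley's formula for trees with given degrees yields $\sum_\vartheta\prod_v(\deg v)!\le C^hh!$. Since $\sigma\gg1/Q$, a factor $Ce^{-|\nu_v|/Q}$ is left at each node.

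In a cube of side $Q$ the numbers $\omega\cdot\nu'$ are at least $P$ apart, by (0.2). Hence
$$\sup_p\sum_{\nu'}e^{-|\nu'|/Q}K_P(\omega\cdot\nu'+p)\le CP^{-2}.$$

Use $1\le\sum_v|k_v|/\lambda$ to select a node. Let its labels be determined by the two constraints, and bound its factor by the supremum in $[V]$. Sum over the other nodes in order of increasing distance from it. At its turn each node occurs in only one remaining propagator, so it contributes $C\sigma^{-2}P^{-2}=CQ^{-2a}$. This proves the bound.

The same argument applies to any nonzero value of $\sum k_v$, which justifies computing $\Phi_\nu$ term by term. By (1.3), the terms of $M_\nu\bar\Theta_\nu$ are estimated in the same way, with $2k_+e^{-\pi k/2}dk$ in place of $\hat V$, where $k_+=\max(k,0)$. ∎

Call a contribution *short* if
$$h\le H,\qquad\sum|\nu_v|\le|\nu|+H,\qquad\sum|k_v|\le\lambda+H .$$
Since $\sigma\Lambda\ll H$, Lemma 5 and (1.2) show that all other contributions add up to $O(e^{-H/C}|M_\nu|)$. We discard them from now on.

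**Lemma 6.** *For $\nu\in\mathcal R$ and real $\mu$ with $0<\bar\mu\le Q^a$,*
$$L_\nu=M_\nu\big(\Theta_\nu+O(Q^{-1/2})\,\bar\Theta_\nu\big).\tag{4.4}$$

*Proof.* (1) *Null lines cancel.* For a fixed labelled tree, (4.3) depends on the root only through $\nu_{v_0}$. If there is no null line, all roots are allowed and $\sum\nu_{v_0}=\nu$.

Otherwise the allowed roots form the intersection $Y$ of the zero sides of the null lines. If $Y$ is not empty, its complement consists of disjoint branches, each of total harmonic $\nu$. A short tree has only one such branch. So $\sum_{v\in Y}\nu_v=0$, and the tree cancels.

By Lemma 4, $L_\nu$ is thus given, up to negligible errors, by the sum of (4.3) without the factor $i\nu_{v_0}$, over short unrooted trees without null lines. For these, $K_P(p_\ell)=p_\ell^{-2}$ by (1.3).

(2) *The main term.* Write
$$\hat V_{\nu_v,s_v}=e^{-\pi k/2}\big(2k_+\,1_{s_v=-1}\,dk+R_v(dk)\big).$$
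Apply (4.1) and (4.2) with $\rho=\frac\pi2-\frac2\Lambda$. On $|k|\le2\Lambda$ the measure $|R_v|$ has mass at most $Q^{1+Ca}$, and away from $0$ it has density at most $Q^{1+Ca}/|k|$.

The exponentials multiply to $e^{-\pi\lambda/2}$. After the substitution $k_v=\lambda y_v$, the terms containing no $R_v$ give $4\pi c_\nu\lambda e^{-\pi\lambda/2}$ times the short part of $\Theta_\nu$. This prefactor is $M_\nu(1-e^{-\pi\lambda})$.

(3) *The remainders.* Fix the tree and the $\nu_v$. On the convex set $\sum k_v=\lambda$, $\sum|k_v|\le\lambda+H$, let $g(k)=\prod_\ell p_\ell^{-2}$. By (1.3),
$$|\log g(k)-\log g(k')|\le16HE_1^{-1}\sum_v|k_v-k'_v| .$$
For a set $W$ of nodes, let $\mathcal I(W)$ be the integral of $g$ with $|R_v|$ at the nodes of $W$ and $2k_+dk$ at the others.

Let $w=\min(E_1,\lambda)/(8H^2)\ge Q^{1-Ca}$. Some node $v^*$ has $k_{v^*}\ge\lambda/H$. For $v\in W\setminus\{v^*\}$ replace $k_v$ by $k_v'=|k_v|+wt_v$, and average over $t_v\in[1,2]$. Restore $\sum k'_v=\lambda$ by changing $k_{v^*}$.

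The latter decreases by at most $3Hw$. Hence $k'_{v^*}\ge\frac12k_{v^*}\ge w$ and $g(k)\le Cg(k')$. The averaged image of $|R_v|$ is supported in $k'\ge w$ and has density at most $Q^{1+Ca}/w\le Q^{-1+Ca}\,k'$. If $v^*\in W$, the density bound gives the same estimate at $v^*$. Therefore
$$\mathcal I(W)\le CH\,(Q^{-1+Ca})^{|W|}\,\mathcal I(\emptyset).$$
Sum over $W\ne\emptyset$ and the labels $s_v$, using $|q_v\cdot q_{v'}|\le1+\beta^2|\nu_v\cdot\nu_{v'}|$. The remainder is at most $Q^{-1+Ca}|M_\nu|\bar\Theta_\nu$. ∎

## §5. Positivity.

For $J=\infty$ and $\mu>0$ all terms of (0.6) are nonnegative, so $\Theta_\nu=\bar\Theta_\nu\ge1$. For finite $J$ some numerators can be negative. Since $\bar\Theta_\nu$ may be large, we need a relative estimate.

**Lemma 7.** *If $\mu>0$, $\bar\mu\le Q^a$ and $\nu\in\mathcal R$, then $0\le\bar\Theta_\nu-\Theta_\nu\le\varepsilon\,\bar\Theta_\nu$.*

*Proof.* Only short terms need be considered. Change the signs of the coordinates so that $\nu$ has nonnegative components. Let $\bar\nu_v$ be the vector of the absolute values of the components of $\nu_v$. Then $\sum_v|\bar\nu_v-\nu_v|=\sum_v|\nu_v|-|\nu|\le H$. So the sums $\nu_Y,\bar\nu_Y$ over sets $Y$ of nodes satisfy
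$$|\bar\nu_Y\cdot\bar\nu_{Y'}-\nu_Y\cdot\nu_{Y'}|\le Q^{1+Ca}.\tag{5.1}$$

If $\beta^2\le Q^{-5/4}$, corresponding numerators of $\Theta_\nu$ and $\bar\Theta_\nu$ have ratio $1+O(Q^{-1/4+Ca})$. There are fewer than $H$ of them in a term, and the lemma follows.

Now let $\beta^2>Q^{-5/4}$, so that $\mu\le Q^{a-3/4}$. Call a line $vv'$ *strong* if $\mu\beta^2\bar\nu_v\cdot\bar\nu_{v'}\ge Q^{-1/2}$, and *weak* otherwise. If a strong line joins $Y$ to $Y'$, then (5.1) gives $\nu_Y\cdot\nu_{Y'}>0$ and
$$1+\beta^2\nu_Y\cdot\nu_{Y'}=\big(1+O(Q^{-1/4+Ca})\big)\,\beta^2\bar\nu_Y\cdot\bar\nu_{Y'} .\tag{5.2}$$
Terms having only strong lines are thus the same in $\Theta_\nu$ and $\bar\Theta_\nu$. It suffices to show that the other terms of $\bar\Theta_\nu$ add up to at most $Q^{-1/2+Ca}\bar\Theta_\nu$.

Contract each maximal cluster $Y$ of nodes connected by weak lines to a single node, with labels $\nu_Y$ and $y_Y=\sum_{v\in Y}y_v$. The result is a short admissible tree with all labels nonzero. The denominators of the strong lines are unchanged.

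We fix the contracted tree and its labels, and sum over the terms that contract to it. The factor $1/h!$ splits, by the multinomial formula, into the corresponding factors for the contracted tree and for each cluster.

Consider a cluster with more than one node, of which $j$ have nonzero label. A node with label zero has only weak lines. Its degree is at least $2$, since no line is null. Hence $j\ge2$, and fewer than $j$ zero nodes have degree $3$ or more.

(1) *Chains.* Along a chain of zero nodes of degree $2$ the number $x_\ell$ is constant and lies outside $[0,1]$. Order the chain so that $d_l=|x_\ell-y_\ell|$ increases, and put $t_l=y_1+\dots+y_l$. By (1.4), $d_l\ge\varsigma+t_l$, so $2y_l/d_l^2\le2/(\varsigma+t_l)$. The sum over all lengths of the chain is at most
$$\sum_{N\ge0}\int_{0<t_1<\dots<t_N<1}\prod_{l=1}^N\frac{2\,dt_l}{\varsigma+t_l}=(1+\varsigma^{-1})^2\le Q^{Ca}.$$
The remaining denominator gives $d_0^{-2}\le Q^{Ca}/(1+x_\ell^2)$. We may therefore suppress the chains. The cluster then has at most $2j$ nodes, with a factor $Q^{Ca}/(1+x_\ell^2)$ on each line. The sum over its shapes, divided by the factorial, is at most $C^j$.

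(2) *Couplings.* At most $j-1$ weak lines have numerator different from $1$, and each such numerator is at most $2Q^{-1/2}/\mu$. By (0.3), these numerators and the factors $c_{\nu_v}$ multiply to at most $c_{\nu_Y}C^jQ^{-(j-1)/2}$.

(3) *Labels.* Fix for the moment the nodes at which the strong lines are attached. Let one nonzero node absorb the constraints on $\nu_Y$ and $y_Y$, and bound its factor $2y_v$ by $2y_Y$. Each other factor $2y_v$ has integral at most $1$.

For $|\nu'|\le2|\nu|$ the numbers $\omega\cdot\nu'/\lambda$ are at least $Q^{-Ca}$ apart. So, summing as in Lemma 5, each remaining label costs $Q^{Ca}$.

(4) *Attachments.* The strong numerators depend on the labels, so step (3) needs a preparation. Round each nonzero component of $\bar\nu_v$ up to a power of $1+1/H$, obtaining $\check\nu_v$. There are at most $Q^{Ca}$ possibilities per node of a nontrivial cluster. By (5.2), the product of the strong numerators is at most $C\prod\beta^2\check\nu_v\cdot\check\nu_{v'}$.

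Perform step (3) with the $\check\nu_v$ fixed, and then sum over the attachments. By bilinearity this gives $C\prod\beta^2\check\nu_Y\cdot\check\nu_{Y'}$. For values of $\check\nu_v$ that actually occur, (5.2) and $(1+1/H)^{2H}\le e^2$ bound it by $C\prod(1+\beta^2\nu_Y\cdot\nu_{Y'})$. These are the numerators of the contracted tree.

Altogether each nontrivial cluster costs $\sum_{j\ge2}Q^{Caj}Q^{-(j-1)/2}\le Q^{-1/2+Ca}$ relative to a single node. There are at most $H$ clusters, so the terms with a weak line add up to at most $C[(1+Q^{-1/2+Ca})^H-1]\,\bar\Theta_\nu$. This is the required bound. ∎

## §6. Homoclinic splitting.

*Proof of Theorem 1.* Lemma 7 and $\bar\Theta_\nu\geq1$ give (i). Together with (4.4) they give
$$L_\nu=M_\nu\Theta_\nu\,(1+O(\varepsilon))\qquad(\nu\in\mathcal R).\tag{6.1}$$

Suppose that $\nu\ne0$ is not relevant and $E(\nu)\le2E_n$. By (0.5), $\nu=\nu'+\nu''$ with $\nu',\nu''\neq0$ and $E(\nu'),E(\nu'')\le E(\nu)-\frac12E_1$. In particular, every nonzero $\nu\notin\mathcal R$ has $E(\nu)\ge\frac32E_1$, and the shortest vectors are relevant.

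For $x\in\mathbb R^n\setminus\{0\}$ let
$$\mathfrak m(x)=\max_{E(\nu)\le2E_n}e^{-E(\nu)}(\nu\cdot x)^2 .$$
A vector decomposed as above contributes at most $4e^{-E_1/2}\mathfrak m(x)$, so the maximum is attained in $\mathcal R$. Cramer's rule, applied to $n$ independent integer vectors of norm at most $E_n$, gives $\mathfrak m(x)\ge Q^{-C}e^{-E_n}|x|^2$. This controls the vectors with $E(\nu)>2E_n$. Since $\delta\Lambda\ll E_1$, (2.3) yields
$$\sum_{\nu\notin\mathcal R}|L_\nu|(\nu\cdot x)^2\le|\mu|e^{-E_1/3}\,\mathfrak m(x)\le e^{-E_1/3}\sum_{\nu\in\mathcal R}|M_\nu|(\nu\cdot x)^2 .\tag{6.2}$$

Let $L''$ be the Hessian of $L$ at $0$. By (6.1) and (6.2), as quadratic forms,
$$-L''=(1+O(\varepsilon))\sum_{\nu\in\mathcal R}M_\nu\Theta_\nu\,\nu\otimes\nu>0 .$$
Let $B=\partial_\psi\alpha(0)=1+O(Q^{-1})$. Expanding (2.6) to second order at $\psi=0$ gives
$$Bx\cdot DBx=x\cdot L''x+O(Q^C|L''x|^2).$$
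Since $L''$ is definite, $|L''x|^2\le C\|L''\|\,|x\cdot L''x|$, and $\|L''\|$ is exponentially small by (2.3). The min–max principle and the Cauchy–Binet formula now give (iii).

For (ii), invert the map $\alpha(\psi)$ and differentiate (2.6), using Cauchy's estimate for the remainder. The remainder and the harmonics outside $\mathcal R$ contribute $O(\mu e^{-1.4E_1})$. This is negligible compared with the term of a shortest vector, even after multiplication by $|\omega|$.

For $\nu\in\mathcal R$ we have $\nu\cdot\alpha-\nu\cdot\psi=t_0\,\omega\cdot\nu+\beta\,\nu\cdot u^1$. This function and its gradient are $O(Q^{1+Ca}\eta)$. So (6.1) gives the stated formulae for $\Delta$ and for $-\omega\cdot\Delta$. By conservation of energy,
$$\Delta h_0=-\omega\cdot\Delta-\frac{(A^u+A^s)\cdot\Delta}{2J}.$$
The last term is negligible by (1.2), because $|A^{u,s}|/J\le C\mu/J\le Q^{-1}$. ∎

*Proof of Theorem 2.* Here (0.2) holds with $a=0$, so $E_1$ and $E_2$ are of order $Q$. The map $\nu\mapsto\omega_0\cdot\nu$ identifies $\mathbb Z^2$ with the ring $\mathbb Z[\gamma]$. The Fibonacci vectors $\nu^{(k)}$ correspond to the units $\gamma^k$, $k\ge0$.

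Each of the pairs $(\nu^{(0)},\nu^{(1)})$ and $(\nu^{(k)},\nu^{(k+2)})$ is a basis of $\mathbb Z^2$ lying in a closed quadrant. The cones they span cover the half plane $\omega_0\cdot\nu>0$, and $E$ is additive on each cone. So only the vectors $\pm\nu^{(k)}$ can be relevant. By (1.2), their index $k$ tends to infinity as $\eta\to0$.

For $\nu=\nu^{(k)}$ use the labels $x_v=\gamma^{-k}\omega_0\cdot\nu_v\in\mathbb Z[\gamma]$, which add up to $1$. Let $*$ denote Galois conjugation, and let $\mathbf e$ solve $\omega_0\cdot\mathbf e=1$, $\omega_0^*\cdot\mathbf e=0$. Then
$$\nu_v=x_v^*\,\nu+(x_v-x_v^*)\,\gamma^k\,\mathbf e .$$

Fix the $x_v$ and let $k\to\infty$. If some $x_v^*<0$, then $\sum|\nu_v|-|\nu|$ is of order $|\nu|$, and the labels are eventually not admissible. Otherwise all $\nu_v$ eventually lie in the quadrant of $\nu$. Then $c_\nu^{-1}\prod c_{\nu_v}=\mu^{j-1}$, where $j$ is the number of nonzero labels. So the termwise limit of (0.6) is
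$$\Theta(\mu,\zeta)=\sum_{h\ge1}\frac{2^{h-1}}{h!}\sum_{\vartheta,\,(x_v)}\mu^{j-1}\int_{y_v\ge0}dy\,\delta\Big(1-\sum_v y_v\Big)\prod_vy_v\prod_{\ell=vv'}\frac{1+\frac\zeta\mu x_v^*x_{v'}^*}{(x_\ell-y_\ell)^2}.\tag{6.3}$$
The sum is over $x_v\in\mathbb Z[\gamma]$ with $\sum x_v=1$, $x_v^*\ge0$ and $x_\ell\ne0,1$. Each term is a polynomial in $\mu,\zeta$ with nonnegative coefficients, because at most $j-1$ lines join nonzero nodes.

In (6.3) we have $0<x_\ell^*<1$. Since the norms of $x_\ell$ and $1-x_\ell$ are nonzero integers, $x_\ell\notin[-1,2]$. In (0.6) we have $|x_\ell^*|\le C$, and ${\rm dist}(x_\ell,[0,1])\ge C^{-1}$ by (1.4).

The set $\{x\in\mathbb Z[\gamma]:|x^*|\le C\}$ is uniformly discrete, again by integrality of the norm, and the $x_\ell$ determine the labels. So both series have a common termwise majorant, independent of $k$. Its part of order $h$ adds up to at most $C^h/(2h-1)!$, where $C$ depends on a bound for $|\mu|+|\zeta|$. Thus $\Theta$ is entire, and dominated convergence gives the stated limit.

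The trees with two nodes give
$$\partial_\zeta\Theta(0,0)=\sum_{x\in\mathbb Z[\gamma],\ 0<x^*<1}x^*(1-x^*)\int_0^1\frac{y(1-y)}{(x-y)^2}\,dy>0 .$$
The same sum without the factor $x^*(1-x^*)$ is a lower bound for $\partial_\mu\Theta(0,0)$.

Finally let $J=\infty$, and let $\mu\neq0$ be fixed and real with $\Theta(\mu,0)\ne0$. The majorant shows that $\bar\Theta_\nu$ is bounded, so (4.4) gives $L_\nu=M_\nu(\Theta(\mu,0)+o(1))$ on $\mathcal R$. The proof of Theorem 1(iii) applies with this in place of (6.1). The bound (6.2) also holds with $M_\nu$ in place of $L_\nu$, so Melnikov's matrix may likewise be restricted to $\mathcal R$. ∎

## §7. Comments.

(1) For $J=\infty$ the Hamiltonian of [GGM] differs from (0.1) by the term $\mu f(\alpha)$. A translation of $A$ by a gradient removes this term without changing $\Delta$, and a mean value of $f$ only changes the gravity. So the theorems apply to that model, including its cutoff $|\nu|\le\eta^{-1}$. For finite $J$ the extra term deforms the torus and is not treated here: our anisochronous results concern the coupling $\cos\varphi-1$.

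(2) In the isochronous golden mean example, with fixed $\mu>0$, the homoclinic determinant is asymptotic to Melnikov's multiplied by $\Theta(\mu,0)^2$. First order theory thus gives the correct dependence on $\eta$, including the oscillations in $\log\eta$, but never the correct constant. For fixed finite $J$ its failure is already visible at $\mu$ of order $\eta^{1/2}$, through the variable $\zeta$.

(3) The factor $\Theta_\nu$ plays the role of the Stokes constant in the periodic theory of [Ge], [BFGS]. Nonvanishing of such constants has been deduced from positivity before, using Borel transforms: in [GS] for the Hénon map, and in [Gu] for one fast frequency. Here it comes from the arithmetic condition (0.5), which keeps $x_\ell$ outside $[0,1]$. The harmonics violating that condition are negligible by (6.2).

(4) We have not optimized $a$. The case of fixed finite $J$ with $\mu$ of order one has $\bar\mu$ of order $Q^2$, and is beyond these estimates. So are trigonometric polynomials of fixed degree, since the lower bound (0.3) is used in an essential way.
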